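\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\epsilon}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathbb I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\TV}{TV}
\newcommand{\exh}{\ex_{\hom}}

\title{The Tur\'an Exponent of High-Dimensional Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

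\begin{document}

\begin{abstract}
Let $\exh(n,X)$ be the largest number of edges in an $n$-vertex $(d+1)$-uniform hypergraph that contains no triangulation of the $d$-dimensional complex $X$. We construct hypergraphs with $n^{d+1-2^{-d+o(d)}}$ edges that contain no triangulation of any closed $d$-manifold. This matches the known upper bound for the sphere, so the Tur\'an exponent of $\Sph^d$ is $d+1-2^{-d+o(d)}$. A lower bound of this shape was previously known only conditionally: Newman and Pavelka derived one from a positive answer to Gromov's open question on the number of triangulated spheres. Our result proves one half of a conjecture of Sankar on the universal exponent of $d$-complexes. Towards the other half, we show that $\exh(n,X)=O(n^{d+1-(d+1)^{-(d+1)}})$ for every $d$-complex $X$, improving the saving $d^{-2d^2}$ of Long, Narayanan, and Yap. The main step is a structure theorem for balanced spheres, which combines the hard Lefschetz theorem with an entropy argument.
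\end{abstract}

\maketitle

\section{Introduction}

Tur\'an-type problems ask how many edges force a graph or hypergraph to contain a given substructure. In the topological version of the problem, only the homeomorphism type of that substructure is prescribed. A $(d+1)$-uniform hypergraph $H$ generates a $d$-dimensional simplicial complex, and a \emph{homeomorph} of a finite $d$-complex $X$ in $H$ is a subcomplex homeomorphic to $X$. The \emph{topological Tur\'an number} $\exh(n,X)$ is the largest number of edges in such a hypergraph on $n$ vertices with no homeomorph of $X$. We study the quantities
\[
\eps(X)=\sup\bigl\{\eps:\exh(n,X)=O(n^{d+1-\eps})\bigr\}
\qquad\text{and}\qquad
\eps_d=\inf_{\dim X=d}\eps(X).
\]
Thus $d+1-\eps(X)$ is the Tur\'an exponent of $X$. The number $\eps_d$ is called the \emph{universal exponent} in dimension $d$.

For graphs, a theorem of Mader \cite{Ma} gives $\eps_1=\eps(\Sph^1)=1$. Brown, Erd\H os, and S\'os \cite{BES} proved that $\exh(n,\Sph^2)=\Theta(n^{5/2})$. The same order of magnitude holds for every closed surface, by work of Kupavskii, Polyanskii, Tomon, and Zakharov \cite{KPTZ} and of Sankar \cite{Sa22}. For general 2-complexes, Keevash, Long, Narayanan, and Scott \cite{KLNS} showed that $\eps_2\geq 1/5$, and Sankar \cite{Sa24} raised this to $1/3$.

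In higher dimensions, Long, Narayanan, and Yap \cite{LNY} proved that $\eps_d\geq d^{-2d^2}$, and pointed out that the exponent is unknown even for the sphere. Newman and Pavelka \cite{NP} showed by iterating the Cauchy--Schwarz inequality that
\begin{equation}\label{eq:CS}
\exh(n,\Sph^d)=O\bigl(n^{d+1-2^{1-d}}\bigr).
\end{equation}
The difficulty lies in the lower bound. A sphere-free hypergraph must avoid triangulations of every size, and the natural random construction requires an estimate for how many there are. Gromov \cite{Gr} asked whether the number of triangulations of $\Sph^d$ with $m$ facets is at most exponential in $m$. This is true for locally constructible spheres, which include the shellable ones \cite{BZ}, but the general question is open even for $d=3$ (see \cite{DP}). Newman and Pavelka proved that a positive answer would give $\eps(\Sph^d)\leq (d+1)/(2^{d+1}-2)$.

Our main result is an unconditional bound with the same exponential rate.

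\begin{theorem}\label{thm:main}
For every $\eta>0$ there is $d_0$ such that the following holds for each $d\geq d_0$. There are $(d+1)$-uniform hypergraphs with $n$ vertices and $\Omega\bigl(n^{d+1-2^{-(1-\eta)d}}\bigr)$ edges that contain no triangulation of any closed $d$-manifold.
\end{theorem}

The triangulations here need not be piecewise linear. Together with \eqref{eq:CS}, the theorem shows that the factor of 2 lost in each dimension by the Cauchy--Schwarz argument is asymptotically necessary.

\begin{corollary}\label{cor:sphere}
As $d\to\infty$, we have $\eps(\Sph^d)=2^{-d+o(d)}$.
\end{corollary}

Sankar \cite{Sa24} conjectured that $\eps_d=2^{-d+o(d)}$ as well. Theorem~\ref{thm:main} proves the upper bound in this conjecture. We do not prove the matching lower bound, but a short separate argument improves the one in \cite{LNY}.

\begin{theorem}\label{thm:universal}
We have $(d+1)^{-(d+1)}\leq\eps_d\leq 2^{-d+o(d)}$.
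\end{theorem}

As in \cite{NP}, our construction is random and partite. The difference is that we never count spheres. We show that every sphere in a partite hypergraph has a \emph{piece} that a random hypergraph is unlikely to contain. This piece is either a bounded set of vertices spanning many faces, or a possibly very large set of facets with a short description. We need no information about the rest of the sphere, and this is how Gromov's question is avoided.

Section~\ref{sec:prelim} states this structure theorem and outlines its proof. Section~\ref{sec:residues} derives the two facts about spheres that we use, and Section~\ref{sec:entropy} contains the entropy argument. We prove the structure theorem and Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorem~\ref{thm:universal} in Section~\ref{sec:universal}. Section~\ref{sec:end} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

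Logarithms are in base 2. We write $\HH$ for Shannon entropy, $\II$ for mutual information, and $\TV$ for total variation distance.

A \emph{homology sphere of rank $N$} is a finite simplicial complex whose facets all have $N$ vertices, and in which the link of every face $\tau$, including the empty face, has the reduced $\mathbb F_2$-homology of $\Sph^{N-1-|\tau|}$. Links in a homology sphere are again homology spheres. A homology sphere of rank 1 is a pair of points, and one of rank 2 is a cycle. By the topological invariance of local homology, every vertex link in a triangulated closed $d$-manifold is a homology sphere of rank $d$.

Fix disjoint sets $V_1,\dots,V_D$, and say that the vertices in $V_s$ have \emph{color} $s$. A set of vertices is \emph{partite} if its elements have distinct colors. We identify partite $D$-sets with tuples $F\in V_1\times\dots\times V_D$. We write $F_s$ for the vertex of color $s$ in $F$ and $F_S$ for the set of vertices with colors in $S$. Complements $S^c$ are taken in $[D]$.

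A \emph{balanced sphere} is a homology sphere of rank $D$ whose facets are partite. The \emph{degree} $\deg\tau$ of a face is the number of facets that contain it. For a facet $F$ and a set $J\subseteq[D]$, the \emph{residue} $R_J(F)$ is the set of facets that agree with $F$ outside $J$. Thus $|R_J(F)|=\deg F_{J^c}$. The residue $R_{\{s\}}(F)$ consists of $F$ and one other facet, which we denote by $\sigma_sF$. We call the involution $\sigma_s$ a \emph{flip}, and we let
\[
w_s(F)=\{F_s,(\sigma_sF)_s\}
\]
be the pair of vertices that it exchanges.

We next define what it means for a set of facets to have a short description. Put
\[
c_D=(D+1)4^D,\qquad \theta=\frac1{3^DD^2c_D},\qquad L=\frac D\theta .
\]
All that matters about $L$ is that it depends only on $D$.

\begin{definition}\label{def:compress}
A \emph{dictionary} is a set $\cD$ of pairs $(\tau,x)$, where $x\notin\tau$ and $\tau\cup\{x\}$ is partite, such that each $\tau$ occurs in at most $L$ pairs. For partite $D$-sets $G$ and $F$, write $G\to F$ if there is $(\tau,x)\in\cD$ such that $\tau\subseteq G$ and $F$ is obtained from $G$ by substituting $x$ for the vertex of the same color.

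A nonempty family $C$ of partite $D$-sets is \emph{$\alpha$-compressible} if there are a dictionary $\cD$ and a subfamily $C_0\subseteq C$, both of size at most $\alpha|C|$, such that every member of $C$ can be reached from $C_0$ by a directed path inside $C$.
\end{definition}

\begin{theorem}\label{thm:structure}
Fix an integer $q\geq 20$, let $D$ be sufficiently large in terms of $q$, and put $r=D-\lfloor D/q\rfloor$. Every balanced sphere of rank $D$ has at least one of the following properties.
\begin{enumerate}[label=(\Alph*)]
\item Some set of at most $D2^{D/q}$ vertices contains at least $2^{(1-(2+\log q)/q)D}$ faces of size $r$.
\item Some family of facets is $\alpha$-compressible, where $\alpha=2^{-(1-18/q)D}$.
\end{enumerate}
\end{theorem}

To see where the difficulty lies, consider a simpler approach. The Dehn--Sommerville relations imply that every balanced sphere has a link of rank $\lceil D/2\rceil$ whose size is bounded in terms of $D$. Excluding all such links from a random hypergraph leads to the bound $\eps(\Sph^d)\leq 2^{-d/2+o(d)}$. This approach cannot go further, because in a join of $D/2$ long even cycles every link of larger rank is large. To reach $2^{-d+o(d)}$, we must gain a factor of 2 from almost every color.

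We distinguish two cases, according to whether most facets lie in a large residue $R_J(F)$ with $|J|=O(D/q)$. Suppose first that they do. The hard Lefschetz theorem implies that adding a typical color to $J$ enlarges the residue by only a bounded factor. It follows that most flips can be read off from a list of the faces of high degree. There are few such faces, which gives (B).

In the other case, we divide the colors into $q$ blocks, each of which has small residues. Starting from a random facet, we resample the vertices one block at a time. The resulting facet has about $D$ bits of entropy at least. Because most pairs of flips commute, we can arrange that a typical one of its vertices has only $o(D)$ bits of entropy, given the starting facet. This gives (A).

\section{Flips and Residues}\label{sec:residues}

Throughout this section we fix a balanced sphere of rank $D\geq2$ with $m$ facets. Our first lemma says that a flip seldom affects which vertices are exchanged by another flip. It is a form of Nikulin's estimate for the average size of a two-dimensional face of a simple polytope \cite{Ni}.

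\begin{lemma}\label{lem:squares}
Choose a facet $F$ and colors $s,t$ independently and uniformly at random. Then $\Pr[w_s(\sigma_tF)\neq w_s(F)]\leq 3/D$.
\end{lemma}

\begin{proof}
Let $(h_0,\dots,h_D)$ be the $h$-vector of the sphere, so that there are $\sum_i\binom{D-i}{k}h_i$ faces of size $D-k$. In particular, $\sum_ih_i=m$. For a homology sphere we have $h_i=h_{D-i}\geq 0$ (see \cite[Chapter II]{St}). By convexity, there are at least $m\binom{D/2}{2}=mD(D-2)/8$ faces of size $D-2$. The number of these faces is also $m\sum_{s<t}\E[1/|R_{\{s,t\}}(F)|]$. Hence
\[
\sum_{s<t}\E\left[\frac14-\frac1{|R_{\{s,t\}}(F)|}\right]\leq\frac{D(D-1)}8-\frac{D(D-2)}8=\frac D8.
\]
For $s\neq t$, the link of $F_{\{s,t\}^c}$ is an even cycle of length $|R_{\{s,t\}}(F)|$. If this length is 4, then $w_s(\sigma_tF)=w_s(F)$. Otherwise the expression in brackets is at least $1/12$. So on average at most $3D$ ordered pairs $s\neq t$ satisfy $w_s(\sigma_tF)\neq w_s(F)$. No pair with $s=t$ does.
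\end{proof}

The second lemma relies on the hard Lefschetz theorem for spheres, due to Adiprasito \cite{Ad} and Papadakis and Petrotou \cite{PP}. We use the version in characteristic 2, for which see also Karu and Xiao \cite[Theorem 1.2]{KX}. Here $\mathbb K[\Sigma]$ denotes the Stanley--Reisner ring of a complex $\Sigma$.

\begin{theorem}[Hard Lefschetz]\label{thm:HL}
Let $\Sigma$ be a homology sphere of rank $N$. There are a field $\mathbb K$ and linear forms $\ell_0,\dots,\ell_N\in\mathbb K[\Sigma]$ such that, in the graded ring $A=\mathbb K[\Sigma]/(\ell_1,\dots,\ell_N)$, multiplication by $\ell_0^{N-2i}$ is a bijection $A_i\to A_{N-i}$ for every $i\leq N/2$.
\end{theorem}

We need only the following consequence, which is the Gr\"unbaum--Kalai--Sarkaria inequality (see \cite{Ad}) with a crude constant.

\begin{corollary}\label{cor:GKS}
Let $\Sigma$ be a homology sphere of rank $N\leq D$, and let $N/2<k\leq N$. One can assign to each face of size $k$ one of its subfaces of size $k-1$, so that no subface is used more than $c_D$ times.
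\end{corollary}

\begin{proof}
Theorem~\ref{thm:HL} with $i=N-k$ gives $A_k=\ell_0A_{k-1}$. Equivalently,
\[
\mathbb K[\Sigma]_k=\sum_{j=0}^N\ell_j\,\mathbb K[\Sigma]_{k-1}.
\]
Let $\cF$ be a nonempty family of faces of size $k$, let $\partial\cF$ be the family of their subfaces of size $k-1$, and let $\Gamma$ be the complex generated by $\cF$. The displayed identity passes to the quotient ring $\mathbb K[\Gamma]$. Every nonzero monomial of degree $k-1$ in that ring is supported inside a member of $\partial\cF$, and each member supports at most $4^k$ such monomials. Therefore
\[
|\cF|\leq\dim\mathbb K[\Gamma]_k\leq(N+1)\dim\mathbb K[\Gamma]_{k-1}\leq c_D|\partial\cF|.
\]
Hall's theorem now gives the assignment.
\end{proof}

\begin{lemma}\label{lem:growth}
All but at most $m/D$ facets $F$ have the following property. For every $J\subseteq[D]$, at most $|J|$ colors $s\notin J$ satisfy
\begin{equation}\label{eq:jump}
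|R_J(F)|<\theta\,|R_{J\cup\{s\}}(F)|.
\end{equation}
\end{lemma}

\begin{proof}
Fix disjoint sets $J,S\subseteq[D]$ with $|S|=|J|+1$. We count the facets that satisfy \eqref{eq:jump} for every $s\in S$.

The link of a face with color set $(J\cup S)^c$ is a homology sphere of rank $2|J|+1$. Apply Corollary~\ref{cor:GKS} with $k=|S|$ in each of these links. This assigns to each face $\rho$ with color set $J^c$ a face $\rho^-$, obtained from $\rho$ by deleting a vertex with color in $S$. No face occurs as $\rho^-$ more than $c_D$ times.

If $F$ is one of the facets being counted, then $\rho=F_{J^c}$ satisfies $\deg\rho<\theta\deg\rho^-$. The degrees of the faces with any given color set sum to $m$. So the number of these facets is at most
\[
\sum_\rho\theta\deg\rho^-\leq\theta c_D|S|m.
\]
Summing over the at most $3^D$ pairs $(J,S)$ gives at most $3^D\theta c_DDm=m/D$ facets.
\end{proof}

Finally, we record a standard isoperimetric inequality.

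\begin{lemma}\label{lem:iso}
Let $F$ be a uniformly random member of a nonempty family $C$ of facets. The expected number of colors $s$ with $\sigma_sF\in C$ is at most $\log|C|$.
\end{lemma}

\begin{proof}
We have $\log|C|=\HH(F)\geq\sum_s\HH(F_s\mid F_{\{s\}^c})=\sum_s\Pr[\sigma_sF\in C]$.
\end{proof}

\section{Flip Systems and Entropy}\label{sec:entropy}

This section produces outcome (A) of Theorem~\ref{thm:structure}. The argument uses no topology, and we will apply it to only a subset of the facets of a sphere. We therefore work in the following setting.

\begin{definition}
A \emph{flip system} is a nonempty finite set $\Omega\subseteq V_1\times\dots\times V_D$ with involutions $\sigma_1,\dots,\sigma_D$ of $\Omega$, where $\sigma_t$ changes no coordinate other than the $t$th. As before, put $w_s(F)=\{F_s,(\sigma_sF)_s\}$. The system is \emph{$K$-commutative} if
\[
\Pr[\sigma_tF=F]\leq K/D\qquad\text{and}\qquad\Pr[w_s(\sigma_tF)\neq w_s(F)]\leq K/D,
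\]
where $F\in\Omega$ and $s,t\in[D]$ are independent and uniform. A set $B\subseteq[D]$ is \emph{small} if every fiber of the map $F\mapsto F_{B^c}$ on $\Omega$ has at most $4^D$ elements.
\end{definition}

\begin{proposition}\label{prop:patch}
Fix $K\geq1$ and an integer $q\geq 20$, and let $D$ be sufficiently large. Let $\Omega$ be a $K$-commutative flip system, and suppose that $[D]$ has a partition into small sets $B_1,\dots,B_q$. Then some set of at most $D2^{D/q}$ vertices contains at least $2^{(1-(2+\log q)/q)D}$ sets of size $r=D-\lfloor D/q\rfloor$, each of which lies in a member of $\Omega$.
\end{proposition}

A \emph{test} is a random function $Y$ from $\Omega$ to a fixed finite set. Its \emph{influence} is
\[
\Inf(Y)=\Pr[Y(\sigma_tF)\neq Y(F)].
\]
Here and below, $F\in\Omega$ and $t\in[D]$ are uniform and independent of each other and of all tests. We distinguish the function $Y$ from its value $Y(F)$; conditioning on $Y$ means conditioning on the whole function. For a partition $\cP$ of $\Omega$, let $\cP(F)$ be the part containing $F$.

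The next lemma shows how to resample one block of colors. It refines the fibers of $F\mapsto F_{B^c}$, separating few flips, so that a given test has low entropy on each part and still has low influence after averaging over the parts. The refinement is found by conditioning on a random number of random samples, as in the pinning lemma of Montanari \cite{Mo} and Raghavendra and Tan \cite{RT}.

\begin{lemma}\label{lem:step}
Let $\Omega$ be a $K$-commutative flip system, let $B$ be small, and let $Y$ be a test with $\Inf(Y)\leq\beta$, where $0<\beta\leq 1$. Put $\gamma=(7K+19)\beta^{1/4}$. There are a deterministic partition $\cP$ of $\Omega$, with $F_{B^c}$ constant on each part, and a test $Y'$, jointly distributed with $Y$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\Pr[t\in B\text{ and }\sigma_tF\notin\cP(F)]\leq\gamma$;
\item $\HH(Y(F)\mid\cP(F),Y)\leq\gamma D$;
\item $\Inf(Y')\leq\gamma$;
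\item for each fixed $G\in\Omega$, conditionally on $Y$, the value $Y'(G)$ is distributed as the value of $Y$ at a uniformly random element of $\cP(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=\lceil\beta^{1/4}D\rceil$ and $a'=\lceil\beta^{-3/4}\rceil$. Sample uniform colors $t_1,\dots,t_a$ and copies $Y^1,\dots,Y^{a'}$ of $Y$, independently of each other and of $F,t,Y$. For $0\leq i<a$ and $0\leq j<a'$, define
\[
Z_{ij}(F)=\bigl(w_{t_1}(F),\dots,w_{t_i}(F),Y^1(F),\dots,Y^j(F)\bigr),\qquad W_{ij}=\bigl(F_{B^c},Z_{ij}(F)\bigr).
\]
In this proof, every entropy is computed with respect to $F$ alone and then averaged over all the other random choices.

As $B$ is small, $\HH(F\mid F_{B^c})\leq 2D$. In an expression conditioned on $W_{ij}$, we may replace $t$ by $t_{i+1}$, or $Y$ by $Y^{j+1}$, without changing its value. The chain rule therefore gives
\[
\sum_{i<a}\HH(w_t(F)\mid W_{i0})\leq 2D
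\]
and, for every $i$,
\[
\sum_{j<a'}\HH(Y(F)\mid W_{ij})\leq 2D,\qquad
\sum_{j<a'}\II\bigl(Y(F);w_t(F)\mid W_{ij}\bigr)\leq\HH(w_t(F)\mid W_{i0}).
\]
Now choose $i$ and $j$ uniformly and independently of everything else. Write $Z=Z_{ij}$ and $W=W_{ij}$, and let $\cP$ be the random partition of $\Omega$ according to the value of $W$. Then
\begin{equation}\label{eq:pin}
\HH(Y(F)\mid W)\leq\frac{2D}{a'}\leq2\beta^{1/4}D,\qquad
\II\bigl(Y(F);w_t(F)\mid W\bigr)\leq\frac{2D}{aa'}\leq2\beta^{1/2}.
\end{equation}
A union bound also gives
\begin{equation}\label{eq:cut}
\Pr[Z(\sigma_tF)\neq Z(F)]\leq(a-1)\frac KD+(a'-1)\beta\leq(K+1)\beta^{1/4}.
\end{equation}

Let $\mu_F$ be the distribution of the values of $Y$ on $\cP(F)$. We will show that
\begin{equation}\label{eq:stable}
\E\,\TV(\mu_F,\mu_{\sigma_tF})\leq(3K+8)\beta^{1/4}.
\end{equation}
Fix $Z$, $Y$, and $t$ for the moment. Let $\mathcal Q$ be the partition of $\Omega$ according to the value of $(F_{B^c},w_t(F))$. The flip $\sigma_t$ permutes the parts of $\mathcal Q$. Indeed, if $t\in B$, it preserves every part. If $t\notin B$, then both $F_t$ and $(\sigma_tF)_t$ are constant on each part, so $\sigma_t$ maps each part into a single part.

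Put
\[
A(F)=\{G\in\mathcal Q(F):Z(G)=Z(F)\},\qquad
A'(F)=\{G\in\mathcal Q(F):Z(\sigma_tG)=Z(\sigma_tF)\},
\]
and let $\nu_F$ be the distribution of the values of $Y$ on $A(F)$. Since $\sigma_t$ permutes the parts of $\mathcal Q$, we have $A'(F)=\sigma_tA(\sigma_tF)$. Thus $\nu_{\sigma_tF}$ is the distribution of the values of $Y\circ\sigma_t$ on $A'(F)$.

Let $U$ be the set of $G\in\Omega$ with $Z(\sigma_tG)\neq Z(G)$ or $Y(\sigma_tG)\neq Y(G)$. If $F\notin U$, then $A(F)\setminus U=A'(F)\setminus U$, and the functions $Y$ and $Y\circ\sigma_t$ agree on this nonempty set. Hence, for every $F$,
\[
\TV(\nu_F,\nu_{\sigma_tF})\leq\mathbf 1_{F\in U}+\frac{|A(F)\cap U|}{|A(F)|}+\frac{|A'(F)\cap U|}{|A'(F)|}.
\]
The sets $A(F)$ partition $\Omega$, as do the sets $A'(F)$. So each of the three terms has mean $|U|/|\Omega|$ over $F$. Averaging over the remaining choices and using \eqref{eq:cut}, we obtain
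\[
\E\,\TV(\nu_F,\nu_{\sigma_tF})\leq3(K+1)\beta^{1/4}+3\beta\leq(3K+6)\beta^{1/4}.
\]
The mutual information in \eqref{eq:pin} is the expected relative entropy of $\nu_F$ with respect to $\mu_F$. Pinsker's inequality and concavity therefore give $\E\,\TV(\nu_F,\mu_F)\leq\beta^{1/4}$. The same bound holds with $\sigma_tF$ in place of $F$, because $\sigma_t$ is a bijection. The triangle inequality now yields \eqref{eq:stable}.

By \eqref{eq:pin}, \eqref{eq:cut}, and \eqref{eq:stable}, we can fix the function $Z$, and hence $\cP$, so that
\[
\Pr[Z(\sigma_tF)\neq Z(F)]+\frac1D\HH(Y(F)\mid\cP(F),Y)+2\,\E\,\TV(\mu_F,\mu_{\sigma_tF})\leq\gamma.
\]
This gives (i) and (ii).

We construct $Y'$ by correlated sampling \cite{Ho,KT}. Take independent pairs $(y_k,u_k)$, $k\geq1$, each uniform on the product of the codomain of $Y$ with $[0,1]$. For $G\in\Omega$, put $Y'(G)=y_k$ for the first $k$ such that $u_k<\mu_G(y_k)$. Conditionally on $Y$, the value $Y'(G)$ has distribution $\mu_G$, which is (iv). Moreover, $G$ and $G'$ select the same index $k$ with probability
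\[
\frac{\sum_y\min(\mu_G(y),\mu_{G'}(y))}{\sum_y\max(\mu_G(y),\mu_{G'}(y))}\geq1-2\TV(\mu_G,\mu_{G'}).
\]
Therefore $\Inf(Y')\leq2\,\E\,\TV(\mu_F,\mu_{\sigma_tF})\leq\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:patch}]
Asymptotic notation refers to $D\to\infty$ with $K$ and $q$ fixed. Let $s$ be a uniformly random color, and let $Y_q$ be the test $G\mapsto G_s$. Its influence is at most $\beta_q=1/D$. Define $\beta_{i-1}=(7K+19)\beta_i^{1/4}$, and note that $\beta_0,\dots,\beta_q$ are all $o(1)$.

For $i=q,q-1,\dots,1$, apply Lemma~\ref{lem:step} to $B_i$ and $Y_i$. We obtain a partition $\cP_i$ and a test $Y_{i-1}$ of influence at most $\beta_{i-1}$, generated from $Y_i$ with fresh randomness.

Independently of $s$ and the tests, define a Markov chain $G^0,\dots,G^q$ by choosing $G^0$ uniformly from $\Omega$ and then $G^i$ uniformly from $\cP_i(G^{i-1})$. Each $G^i$ is uniform on $\Omega$, and the $i$th step changes only the colors in $B_i$. Write $G=G^q$.

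\begin{claim}\label{claim:low}
We have $\HH(G_s\mid G^0,s)=o(D)$.
\end{claim}

\begin{proof}
By (iv) and downward induction on $i$, the following holds for every $F\in\Omega$. Conditionally on $s$, the value $Y_i(F)$ is distributed as $G_s$ given $G^i=F$. Thus $(G^{i-1},G^i,s,G_s)$ has the same distribution as $(G^{i-1},G^i,s,Y_i(G^i))$. By the Markov property, and because $(s,Y_i)$ is independent of the chain,
\begin{align*}
\HH(G_s\mid G^{i-1},s)-\HH(G_s\mid G^i,s)
&=\II\bigl(Y_i(G^i);G^i\mid G^{i-1},s\bigr)\\
&\leq\II\bigl(Y_i(G^i);G^i\mid G^{i-1},s,Y_i\bigr)\\
&\leq\HH\bigl(Y_i(G^i)\mid\cP_i(G^i),Y_i\bigr)\leq\beta_{i-1}D.
\end{align*}
The last line uses $\cP_i(G^i)=\cP_i(G^{i-1})$ and (ii). Sum over $i$, noting that $\HH(G_s\mid G^q,s)=0$.
\end{proof}

We next bound the entropy of the whole tuple $G$ from below. We will later discard some coordinates, so we first hash the vertices to limit the entropy that any one coordinate can carry. By considering a random map, we can fix $\chi\colon V_1\cup\dots\cup V_D\to[q]$ with
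\[
\Pr\bigl[\chi(F_t)=\chi((\sigma_tF)_t)\bigr]\leq\frac1q+\frac KD.
\]
We apply $\chi$ to tuples coordinatewise.

\begin{claim}\label{claim:high}
We have $\HH(\chi(G)\mid G^0)\geq(1-1/q-o(1))D$.
\end{claim}

\begin{proof}
The tuple $G$ agrees with $G^i$ on $B_1\cup\dots\cup B_i$. By the chain rule and the Markov property,
\[
\HH(\chi(G)\mid G^0)\geq\sum_{i=1}^q\HH\bigl(\chi(G^i_{B_i})\mid G^0,G^{i-1}\bigr)=\sum_{i=1}^q\HH\bigl(\chi(F_{B_i})\mid\cP_i(F)\bigr).
\]
The unordered pair $\{F,\sigma_tF\}$ determines all coordinates of $F$ other than the $t$th. Applying the chain rule again, the right side is at least
\[
\sum_{i=1}^q\sum_{t\in B_i}\HH\bigl(\chi(F_t)\mid\cP_i(F),\{F,\sigma_tF\}\bigr).
\]
Each summand equals the probability, for that value of $t$, that $\sigma_tF\in\cP_i(F)$ and $\chi(F_t)\neq\chi((\sigma_tF)_t)$. By (i) and the choice of $\chi$, the sum is at least $(1-1/q-K/D-\sum_i\beta_{i-1})D$.
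\end{proof}

For $F\in\Omega$, let $P(F)$ be the set of vertices $x$ with $\Pr[x\in G\mid G^0=F]\geq2^{-D/q}$. It has at most $2^{D/q}$ vertices of each color. Let $N$ be the maximum, over $F$, of the number of $r$-subsets of $P(F)$ that lie in a member of $\Omega$. It remains to bound $N$ from below.

By the definition of entropy and Claim~\ref{claim:low},
\[
\frac Dq\Pr[G_s\notin P(G^0)]\leq\HH(G_s\mid G^0,s)=o(D).
\]
Hence $\E|G\setminus P(G^0)|=o(D)$. With probability $1-o(1)$, then, at least $r$ vertices of $G$ lie in $P(G^0)$. Given this event and $G^0$, the tuple $\chi(G)$ takes at most $Nq^{D-r}$ values. It always takes at most $q^D$ values. Thus
\[
\HH(\chi(G)\mid G^0)\leq1+\log N+\frac Dq\log q+o(D).
\]
Claim~\ref{claim:high} now gives $\log N\geq(1-(1+\log q)/q-o(1))D$, which suffices for large $D$.
\end{proof}

\section{Proof of the Main Result}\label{sec:main}

We first prove the structure theorem, and then show that a random hypergraph avoids both of its outcomes.

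\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let the sphere have $m$ facets, and put $b=\lceil D/q\rceil$. For each facet $F$, define
\[
j(F)=\min\{|J|:|R_J(F)|\geq4^D\}.
\]
If $m<4^D$, then $j(F)=\infty$ for every $F$. Otherwise $j$ is finite everywhere, and a flip changes it by at most 1, since $R_J(F)\subseteq R_{J\cup\{t\}}(\sigma_tF)$.

For an integer $h$, split the facets into
\[
\Omega_-=\{F:j(F)\leq h\}\qquad\text{and}\qquad\Omega_+=\{F:j(F)>h\}.
\]
Call a pair $(F,t)$ \emph{crossing} if $F$ and $\sigma_tF$ lie on different sides. Each of the $Dm$ pairs is crossing for at most one $h$. We may therefore fix $h\in\{b,\dots,2b-1\}$ for which there are at most $Dm/b\leq qm$ crossing pairs. The theorem follows from the next two claims.

\begin{claim}
If $|\Omega_+|\geq m/2$, then (A) holds.
\end{claim}

\begin{proof}
For $F\in\Omega_+$, put $\sigma'_tF=F$ if $(F,t)$ is crossing, and $\sigma'_tF=\sigma_tF$ otherwise. This makes $\Omega_+$ a flip system. Write $w'_s(F)=\{F_s,(\sigma'_sF)_s\}$.

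Choose $F\in\Omega_+$ and $s,t\in[D]$ independently and uniformly. Then $\Pr[\sigma'_tF=F]\leq2q/D$. If $w'_s(\sigma'_tF)\neq w'_s(F)$, then either $\sigma'_s$ fixes one of $F$ and $\sigma'_tF$, or $w_s(\sigma_tF)\neq w_s(F)$. The first event has probability at most $4q/D$. The second has probability at most $6/D$, by Lemma~\ref{lem:squares} and the assumption $|\Omega_+|\geq m/2$. So the system is $(4q+6)$-commutative.

Partition $[D]$ into $q$ sets of size at most $b$. Each of them is small, because $j(F)>b$ on $\Omega_+$. Proposition~\ref{prop:patch} now gives (A).
\end{proof}

\begin{claim}
If $|\Omega_-|\geq m/2$, then (B) holds.
\end{claim}

\begin{proof}
Let $\cD$ consist of all pairs $(\tau,x)$ with $x\notin\tau$ such that $\tau\cup\{x\}$ is a face and
\[
\deg(\tau\cup\{x\})\geq\max(4^D,\theta\deg\tau).
\]
For a given $\tau$, at most $1/\theta$ vertices $x$ of each color qualify, so $\cD$ is a dictionary. The degrees of all faces sum to $2^Dm$, so at most $2^{-D}m$ faces have degree at least $4^D$. Hence $|\cD|\leq D2^{-D}m$.

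Suppose that $F\in\Omega_-$ has the property in Lemma~\ref{lem:growth}. Choose $J$ with $|J|<2b$ and $|R_J(F)|\geq4^D$. All but at most $4b$ colors $s$ lie outside $J$ and violate \eqref{eq:jump}. For such a color, put $\tau=F_{(J\cup\{s\})^c}$. Then $(\tau,F_s)\in\cD$ and $\tau\subseteq\sigma_sF$, so $\sigma_sF\to F$. Including the at most $m/D$ exceptional facets, the relation $\sigma_sF\to F$ fails for at most
\[
4b|\Omega_-|+m\leq(4b+2)|\Omega_-|
\]
pairs $(F,s)$ with $F\in\Omega_-$.

Form a graph on $\Omega_-$ by joining $F$ to $\sigma_sF$ whenever both lie in $\Omega_-$, and both $F\to\sigma_sF$ and $\sigma_sF\to F$ hold. This graph has maximum degree at most $D$. For large $D$, its average degree is at least
\[
D-2(4b+2)-2q\geq(1-9/q)D.
\]
By Lemma~\ref{lem:iso}, a component with fewer than $1/\alpha$ facets has average degree less than $(1-18/q)D$. Such components therefore cover at most half of $\Omega_-$.

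Let $C$ be the union of the other components, and let $C_0$ contain one facet from each of them. Then $|C_0|\leq\alpha|C|$, and every member of $C$ can be reached from $C_0$ inside $C$. Finally, $|C|\geq m/4$, so $|\cD|\leq4D2^{-D}|C|\leq\alpha|C|$ for large $D$.
\end{proof}

Since one of $\Omega_+$ and $\Omega_-$ contains at least half of the facets, the proof is complete.
\end{proof}

Outcome (A) concerns faces of size $r$ rather than facets. To exclude it, we take our edges from among the cliques of a random $r$-uniform hypergraph, a device also used by Fox, Sankar, Simkin, Tidor, and Zhou \cite{FSSTZ}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eta<1$. Fix $q$ with $(21+2\log q)/q\leq\eta$, and let $D=d$ be sufficiently large in terms of $q$ and $\eta$. Take $r$ and $\alpha$ from Theorem~\ref{thm:structure}, and put
\[
v_0=D2^{D/q},\qquad N_0=2^{(1-(2+\log q)/q)D},\qquad \delta=2^{-(1-(19+\log q)/q)D},\qquad k=1+\binom Dr.
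\]
Since $\binom Dr\leq(eq)^{D/q}$, for large $D$ we have
\begin{equation}\label{eq:params}
\delta N_0\geq v_0+1,\qquad\delta\geq4D\alpha,\qquad k\delta\leq2^{-(1-\eta)D}\leq\tfrac12.
\end{equation}
From now on $D$ is fixed, each $V_s$ has $n$ vertices, and $n\to\infty$.

Select each partite $r$-set and each partite $D$-set independently with probability $p=n^{-\delta}$. Let $H_0$ consist of the selected $D$-sets all of whose $r$-subsets are also selected. Then $\E\,e(H_0)=p^kn^D$. We consider two bad events.

The first is that some set of at most $v_0$ vertices contains at least $N_0$ selected $r$-sets. By \eqref{eq:params}, this has probability $O(n^{v_0}p^{N_0})=O(1/n)$.

The second is that all members of some $\alpha$-compressible family $C$ are selected. Such a family has size $M\geq1/\alpha$, because $C_0$ is nonempty. Let us count the families of size $M$. There are $O(n^D)$ possible dictionary entries and $n^D$ partite $D$-sets. So for large $n$ there are at most $n^{3D\alpha M}$ choices of $\cD$ and $C_0$.

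Once $\cD$ is chosen, each partite $D$-set has at most $2^DL$ out-neighbors. We can then recover $C$ by a breadth-first search from $C_0$, provided that at each of the $M$ sets visited we are told which out-neighbors belong to $C$. With $\Lambda=2^{2^DL}$, it follows that there are at most $(\Lambda n^{3D\alpha})^M$ compressible families of size $M$. By \eqref{eq:params}, the second bad event has probability at most
\[
\sum_{M\geq1/\alpha}\bigl(\Lambda n^{3D\alpha}p\bigr)^M\leq\sum_{M\geq1/\alpha}\bigl(\Lambda n^{-D\alpha}\bigr)^M=O(n^{-D}).
\]

The two bad events contribute $O(n^{D-1})$ to $\E\,e(H_0)$, while $\E\,e(H_0)\geq n^{D-1/2}$. We may therefore fix an outcome in which neither occurs and $e(H_0)\geq\frac12n^{D-k\delta}$. By Theorem~\ref{thm:structure}, the hypergraph $H_0$ contains no homology sphere of rank $D$.

Let $V_{d+1}$ be a set of $n$ new vertices, and define
\[
H=\{F\cup\{v\}:F\in H_0,\ v\in V_{d+1}\}.
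\]
This hypergraph has $(d+1)n$ vertices and at least $\frac12n^{d+1-2^{-(1-\eta)d}}$ edges. A triangulated closed $d$-manifold in $H$ would have a vertex in $V_{d+1}$. The link of that vertex would be a homology sphere of rank $D$ in $H_0$, which is impossible. Adding isolated vertices handles the remaining numbers of vertices.
\end{proof}

\section{The Universal Exponent}\label{sec:universal}

The upper bound in Theorem~\ref{thm:universal} follows from Theorem~\ref{thm:main}, since $\eps_d\leq\eps(\Sph^d)$. For the lower bound, we embed a barycentric subdivision by a form of dependent random choice (see \cite{FS}).

Let $a_j$ be the number of ordered partitions of a $j$-element set into nonempty blocks. Then $a_j\leq j^j$ and $a_j=1+\sum_{0<i<j}\binom jia_i$. The following proposition thus completes the proof of Theorem~\ref{thm:universal}.

\begin{proposition}\label{prop:upper}
Every finite $d$-complex $X$ satisfies $\exh(n,X)=O(n^{d+1-1/a_{d+1}})$.
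\end{proposition}

\begin{proof}
By enlarging $X$, we may assume that it is pure. Let $N$ be its number of nonempty faces. Let $H$ be a $(d+1)$-uniform hypergraph on $n$ vertices with $pn^{d+1}$ ordered edges, where $p\geq17N^2n^{-1/a_{d+1}}$. We show that $H$ contains the barycentric subdivision of $X$. Put $A=\lceil16N^2/p\rceil$, so that $A^{a_{d+1}}\leq n$.

Choose an ordered edge $u=(u_0,\dots,u_d)$ uniformly at random. Independently, for each nonempty face $x$ of $X$, choose a list $U_x$ of $A^{a_{|x|}}$ independent uniformly random vertices. We process the faces in order of dimension. We try to choose distinct vertices $\psi(x)\in U_x$ so that
\begin{equation}\label{eq:flag}
(\psi(x_0),\dots,\psi(x_k),u_{k+1},\dots,u_d)\text{ is an ordered edge}
\end{equation}
for every chain $x_0\subset\dots\subset x_k$ with $\dim x_i=i$. If this succeeds for all faces, then $\psi$ embeds the barycentric subdivision.

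Consider a face $x$ of dimension $k$. By the recurrence for $a_j$, there are at most $M=A^{a_{k+1}-1}$ ways to choose $\psi(y)\in U_y$ for all nonempty $y\subsetneq x$. For each such choice, let $T(\psi)$ be the set of vertices which, if used as $\psi(x)$, satisfy \eqref{eq:flag} for every chain ending at $x$. This set depends on $u$ only through $u_{k+1},\dots,u_d$.

Put $\rho=p/(4NM)$. Consider the event that $u_k\in T(\psi)$ and $|T(\psi)|<\rho n$ for at least one of these choices. For a uniformly random tuple $u\in V(H)^{d+1}$, this event would have probability at most $M\rho$. For a uniformly random ordered edge, it therefore has probability at most $M\rho/p=1/(4N)$.

The choice actually made has $u_k\in T(\psi)$, by \eqref{eq:flag} for the previous dimension or, when $k=0$, because $u$ is an edge. So, outside the event above, $|T(\psi)|\geq\rho n\geq\rho AM\geq4N$. Whenever $|T(\psi)|\geq\rho n$, at least $\rho n/2$ vertices of $T(\psi)$ are unused. The list $U_x$ has length $AM$ and is independent of the process so far, so it misses all of these vertices with probability at most $e^{-\rho AM/2}\leq e^{-2N}$.

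Summing over the faces, the process fails with probability at most $1/4+Ne^{-2N}<1$.
\end{proof}

\section{Concluding Remarks}\label{sec:end}

We have determined the exponential rate at which $\eps(\Sph^d)$ decays. Two natural problems remain.

\subsection{The exact exponent of the sphere}
The error term in Corollary~\ref{cor:sphere} decays slowly, because each application of Lemma~\ref{lem:step} takes a fourth root of the influence. In particular, Theorem~\ref{thm:main} says nothing new for small $d$. It also does not distinguish the bound $2^{1-d}$ in \eqref{eq:CS} from the value $(d+1)/(2^{d+1}-2)$ conjectured in \cite{NP}. It would be interesting to come within a polynomial factor of these without counting spheres.

\begin{question}
Is $\eps(\Sph^d)\leq d^{O(1)}2^{-d}$?
\end{question}

\subsection{Arbitrary complexes}
In view of Theorem~\ref{thm:universal}, Sankar's conjecture is now equivalent to the embedding statement $\eps_d\geq2^{-d-o(d)}$. Even the weaker bound $\eps_d\geq2^{-O(d)}$, also proposed in \cite{Sa24}, remains unproved. Barycentric subdivisions cannot give it. For large $t$, the barycentric subdivision of the complete $d$-complex on $t$ vertices has about $(d+1)!$ times as many facets as vertices, so it is absent from random hypergraphs of density $n^{-2/(d+1)!}$. A proof would need sparser triangulations, and the torus is a natural first case.

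\begin{question}
Does the $d$-dimensional torus satisfy $\eps(\mathbb T^d)\geq2^{-O(d)}$?
\end{question}

\end{document}
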